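\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\BB{\mathbb{B}}
\newcommand\HH{\mathfrak{H}}
\newcommand\OO{\mathcal{O}}
\newcommand\OK{\mathcal{O}_K}
\newcommand\GG{\mathcal{G}}
\newcommand\EE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\ee{\mathbf{e}}
\newcommand\adeg{\operatorname{\widehat{deg}}}
\newcommand\im{\operatorname{Im}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Frac{\operatorname{Frac}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\SL{\operatorname{SL}}
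\newcommand\PSL{\operatorname{PSL}}
\newcommand\SU{\operatorname{SU}}

\title[Abelian schemes over modular curves]{On abelian schemes over modular curves and their theta constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14K10, 14G40, 11G18}
\keywords{abelian schemes, semi-stable reduction, modular curves, ball quotients}

\begin{document}

\begin{abstract}
We prove that an abelian scheme over an arithmetic surface can degenerate along a section only if the cotangent line of this section, with its hyperbolic cusp metric, has non-negative arithmetic degree, and that degree zero occurs only for modular families. We deduce that abelian schemes over integral modular curves of any level come from the universal elliptic curve, up to a factor with good reduction at the cusps. We also deduce that a proper holomorphic map between non-compact congruence ball quotients is totally geodesic as soon as the level of the target is divisible by $12$.
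\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Notations}\label{notations}
We write $\HH$ for the upper half-plane and $\ee(z)=\exp(2\pi iz)$. For $N\geq 3$, we denote by $Y(N)$ the modular curve $\Gamma(N)\backslash\HH$, defined over $\Q(\zeta_N)$, by $X(N)$ its compactification and by $\EE$ the universal elliptic curve.

Let $K$ be a number field and $\OK$ its ring of integers. Let $S$ be a smooth separated $\OK$-scheme of finite type whose fibres are irreducible curves, and let $P\in S(\OK)$ be a section. We put $U=S_K\setminus\{P_K\}$ and we assume that this curve is hyperbolic. For each embedding $\sigma:K\to\C$, we choose a uniformization $U_\sigma=\Gamma_\sigma\backslash\HH$ in which $P$ is the cusp $\infty$ and its stabilizer is generated by $z\mapsto z+1$. The function $q_\sigma=\ee(z)$ is then a local parameter at $P$, well defined up to a constant of modulus $1$. We equip the invertible $\OK$-module $\omega_P=P^*\Omega^1_{S/\OK}$ with the norms given by $\|dq_\sigma\|_\sigma=1$. Its arithmetic degree is
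$$\adeg\omega_P=\log\#(\omega_P/\OK\alpha)-\sum_\sigma\log\|\alpha\|_\sigma\qquad(\alpha\in\omega_P,\ \alpha\neq0).$$

We say that an abelian scheme $A$ over $U$ is \emph{vertically semi-stable} if it has semi-stable reduction at the generic point of every closed fibre of $S$. This holds if $A$ extends to an abelian scheme over $S\setminus P$. It also holds, whatever the model $S$, if $A[12]$ is constant (Theorem \ref{SGA} below).

\subsection{Abelian schemes and modular curves}
Fontaine \cite{Fon} and Abrashkin \cite{Abr} showed that there is no non-zero abelian scheme over $\Z$, thus extending Minkowski's theorem from finite \'etale covers to abelian varieties. For arithmetic surfaces, the case of finite covers has been studied by Ihara \cite{Iha}, Bost \cite{Bos}, and Bost and Charles \cite{BC}, by means of algebraicity criteria along a section whose normal bundle has positive arithmetic degree. The cusps of modular curves are the limiting case, where this degree is zero. There Calegari, Dimitrov and Tang \cite{CDT} proved that a modular function with integral expansion at a cusp is invariant under a congruence subgroup. We treat here the corresponding question for abelian schemes which degenerate along the section, including the limiting case.

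Over $\C$, the Arakelov inequality of Faltings \cite{Fal} bounds the degree of the Hodge bundle of a semi-stable family. Viehweg and Zuo \cite{VZ} showed that a degenerating family which reaches the bound is essentially a power of $\EE$, up to a constant factor. We obtain an arithmetic inequality with the same extremal families, in which only the base appears (Theorems \ref{inequality} and \ref{equality} below).

\begin{thm}\label{intro1}
Let $A$ be a vertically semi-stable abelian scheme over $U$ with bad reduction at $P_K$. Then
$$\adeg\omega_P\geq0.$$
If equality holds, then for every $\sigma$ a conjugate of $\Gamma_\sigma$ is commensurable with $\PSL_2(\Z)$, and $A_\sigma$ is isogenous to a product $A_1\times A_2$, where $A_2$ has good reduction at $P$ and $A_1$ becomes isogenous to a power of $\EE$ over a finite \'etale cover of $U_\sigma$.
\end{thm}

The proof applies the product formula to the leading coefficients of a sequence of theta constants. They are Fourier coefficients of a theta function along the torus of the degenerate fibre, as in the theory of Mumford \cite{Mum} and Faltings--Chai \cite[Chapter II]{FC}. We construct them from torsion points, so that we never have to extend $A$ over the closed points of $S$.

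The case of equality applies to modular curves of every level. Since vertical semi-stability can be forced by a level structure, it also gives a statement about complex families (Theorem \ref{modular}).

\begin{thm}\label{intro2}
Let $A$ be an abelian scheme over $Y(N)_\C$. Suppose either that $A$ comes from an abelian scheme over the integral model of $Y(N)$ over the ring of all algebraic integers, or that $A[12]$ is constant. Then $A$ is isogenous to $A_1\times A_2$, where $A_2$ extends to an abelian scheme over $X(N)_\C$ and $A_1$ becomes isogenous to a power of $\EE$ over a finite \'etale cover.
\end{thm}

The second assertion is false for non-congruence subgroups of $\SL_2(\Z)$ (Remark \ref{counterexample}).

We deduce a rigidity theorem for ball quotients. Siu \cite{Siu} asked whether holomorphic embeddings between compact ball quotients of dimension at least $2$ are totally geodesic. Cao and Mok \cite{CM} proved it when the dimension of the target is less than twice that of the source, and Koziarz and Mok \cite{KoM} excluded submersions onto quotients of smaller dimension. On the other hand, there exist surjective maps which are not totally geodesic (see \cite{Tol,Der}). We settle the analogue of Siu's question for non-compact congruence quotients of sufficiently divisible level, with no assumption on the dimensions or on the rank of the map (Theorem \ref{ball}; the terms are defined just before it).

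\begin{thm}\label{intro3}
Let $X$ and $X'$ be Picard modular varieties, the level of $X'$ being divisible by $12$. Every holomorphic map $X\to X'$ whose image is not relatively compact, and in particular every proper one, is a totally geodesic isometric immersion.
\end{thm}

The method needs a degeneration. It says nothing about the factor $A_2$ of Theorem \ref{intro2}, nor about Siu's original question for compact quotients.

\section{Degenerations of abelian varieties}

\subsection{Semi-stable reduction}\label{finiteplace}
We first recall the facts that we need from \cite[Expos\'e IX, 2.4, 3.2, 3.5 and 4.7]{SGA7}.

\begin{thm}[Grothendieck, Raynaud]\label{SGA}
Let $B$ be an abelian variety over the fraction field of a discrete valuation ring, and $\ell$ a prime invertible in this ring.
\begin{enumerate}[(i)]
\item $B$ has semi-stable (resp.\ good) reduction if and only if inertia acts unipotently (resp.\ trivially) on $T_\ell B$. In that case $(\gamma-1)^2=0$ for every $\gamma$ in the inertia group.
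\item If $B$ has semi-stable reduction, its semi-abelian model is the identity component of its N\'eron model. Lifting torsion points identifies the Tate module of the special fibre with the inertia invariants of $T_\ell B$, and the Tate module of its maximal torus with the saturation of $(\gamma-1)T_\ell B$, where $\gamma$ generates tame inertia.
\item If $B[n]$ is constant for some $n\geq3$ invertible in the ring, then $B$ has semi-stable reduction.
\end{enumerate}
\end{thm}

Until the end of Section \ref{thetaconstants}, $A$ is a vertically semi-stable abelian scheme of relative dimension $g$ over $U$.

Let $v$ be a finite place of $K$, of residue characteristic $p$. We denote by $\OO$ the ring of integers of the completed maximal unramified extension of $K_v$, by $\varpi$ a uniformizer, and by $t$ a local equation of $P$ at the closed point $P(v)$. We put $R=\OO[[t]]$. There is a natural map $\Spec R\to S$, and $A$ induces an abelian scheme over $R[1/\varpi t]$.

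\begin{lem}\label{tame}
\begin{enumerate}[(i)]
\item $A$ has semi-stable reduction at $P_K$.
\item Suppose that the maximal torus $T$ of its fibre at $P_K$ is split, and let $\ell\neq p$. The points of $A(\OO[1/p]((t)))$ which lift the $\ell$-power torsion of $T$ belong to $A(\Frac R)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell\neq p$. The inertia group at $(\varpi)$ acts unipotently on $T_\ell A$, hence through a pro-$\ell$ group, and the residue field at $(t)$ has characteristic $0$. So $T_\ell A$ is tamely ramified. By Abhyankar's lemma \cite[Expos\'e XIII, 5.3]{SGA1}, the fundamental group of $R[1/\varpi t]$ acts through the Galois group of the extension obtained by adjoining the roots of $\varpi$ and of $t$ of order prime to $p$. This group is the product of the two tame inertia groups, each equal to $\prod_{\ell'\neq p}\Z_{\ell'}(1)$. A generator of the latter gives commuting generators $\gamma_\varpi$ and $\gamma_t$.

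The eigenvalues of the local monodromy of $A_\sigma$ around $P$ are roots of unity, and those of $\gamma_t$ have the same orders. These orders are therefore prime to $p$. As $p$ is arbitrary, they are equal to $1$, which gives (i).

We now have $(\gamma_\varpi-1)^2=(\gamma_t-1)^2=0$. The fibre of $A$ at $t=\varpi$ is an abelian variety over $\OO[1/p]$ on which inertia acts through the unipotent element $\gamma_\varpi\gamma_t$. Hence
$$0=(\gamma_\varpi\gamma_t-1)^2=2(\gamma_\varpi-1)(\gamma_t-1).$$
The saturation of $(\gamma_t-1)T_\ell A$ is thus fixed by both generators, and (ii) follows from Theorem \ref{SGA} (ii).
\end{proof}

It follows that $A$ extends to a semi-abelian scheme $\GG$ over the complement $S^\circ$ of finitely many closed points of $S$. We denote by $G_0$ its fibre at $P_K$, and by $r$ the dimension of the torus $T\subset G_0$. Replacing $K$ by a finite extension $K'$ preserves the hypotheses and multiplies $\adeg\omega_P$ by $[K':K]$. We may therefore assume that $T$ is split, and we fix an isomorphism $T\simeq\mathbb G_m^r$.

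Over the local ring of $S$ at $P_K$, the scheme $\GG$ is quasi-projective \cite[6.4, Theorem 1]{BLR}. We choose there a very ample line bundle $L_0$ and a section $s_0$ which does not vanish at the origin of $G_0$. Since $\GG$ is regular, $L_0$ extends to a line bundle on $\GG$, which we rigidify along the zero section. We put
$$L=(L_0\otimes[-1]^*L_0)^{\otimes2},\qquad s=(s_0\otimes[-1]^*s_0)^{\otimes2}.$$
For every $n\in\Z$ there is a unique isomorphism of rigidified line bundles on $\GG$
\begin{equation}\label{cube}
[n]^*L\simeq L^{\otimes n^2}.
\end{equation}
Indeed, it exists on the generic fibre. Its divisor comes from $S^\circ$ because the fibres of $\GG$ are integral, and is zero because of the rigidification. For the same reason, the polar divisor of $s$ is the inverse image of an effective divisor $Z$ of $S$. This divisor does not contain $P$.

\subsection{Periods at a cusp}\label{periods}
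We fix $\sigma$ and omit it from the notation when possible. The pull-back of $A_\sigma$ to $\HH$ is a family of tori $V_z/\Lambda$, where $\Lambda$ is a fixed lattice and $V_z$ is the space $V=\Lambda\otimes\R$ with a complex structure depending on $z$. Let $\psi$ be the Riemann form of $L$, and $\gamma$ the local monodromy at $P$.

Each element of $H_1(G_0,\Z)$ extends to a holomorphic section of the kernel of $\exp:\operatorname{Lie}\GG\to\GG$ over a small disc $D$ centred at $P$. By Theorem \ref{SGA} (ii), this identifies $W=H_1(T,\Z)$ with the saturation of $(\gamma-1)\Lambda$, and $H_1(G_0,\Z)$ with $\Lambda^{\gamma}=W^\perp$. We complete the basis $e_1,\dots,e_r$ of $W$ given by $T\simeq\mathbb G_m^r$ to a basis $e_1,\dots,e_g$ of a Lagrangian sublattice of $\Lambda$, and then to a symplectic basis $e_1,\dots,e_g,e'_1,\dots,e'_g$ of $\Lambda\otimes\Q$.

The $e_i$ identify $V_z$ with $\C^g$. With the usual choice of signs, the coordinates of the $e'_j$ form a symmetric matrix $\tau(z)$ with positive definite imaginary part. The vectors fixed by $\gamma$ have coordinates invariant under $z\mapsto z+1$, and
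$$\tau(z+1)=\tau(z)+b,$$
where $b$ is a rational symmetric matrix of rank $r$ which is zero outside its upper left $r\times r$ block. We put
$$\tau(z)=bz+\tau_0(q),\qquad Y(q)=\im\tau_0(q)\qquad(0<|q|<1).$$
For a vector $w$ with $g$ coordinates, we write $w=(w_1,w_2)$, where $w_1$ consists of the first $r$ ones. We also regard $b$ as a form on $\R^r$. The following lemma is a version of the classical Schwarz--Julia lemma.

\begin{lem}\label{julia}
The function $\tau_0$ is holomorphic on the unit disc, and $b$ is positive definite on $\R^r$. For $|q|<1$, the matrix $Y(q)$ is positive semi-definite, its kernel does not depend on $q$, and its lower right block of size $g-r$ is positive definite.
\end{lem}

\begin{proof}
Let $y\in\R^g$ be non-zero, $c=y\cdot by$ and $\phi=y\cdot\tau_0y$. From $\im\tau>0$ we get
$$\im\phi(q)>\frac{c}{2\pi}\log|q|,$$
that is $|\ee(\phi)|<|q|^{-c}$. So $\ee(\phi)$ is meromorphic at $0$. As it has a logarithm on the punctured disc, it has neither a zero nor a pole, and $\phi$ is holomorphic at $0$. Letting $q$ tend to $0$ gives $c\geq0$. Letting $|q|$ tend to $1$, the minimum principle gives $\im\phi\geq0$, and shows that $\im\phi$ vanishes identically if it vanishes at one point. This does not happen if $y_1=0$, since then $c=0$. All the assertions follow.
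\end{proof}

The vectors $e_i$, and the $e'_j$ with $j>r$, are holomorphic sections of $\operatorname{Lie}\GG$ over $D$ and they span $\operatorname{Lie}G_0$. By the lemma, the latter are combinations of the former with coefficients holomorphic at $0$. The $e_i$ thus form a frame over the whole of $D$, and we get a map $\exp:\C^g\times D\to\GG$ which is invariant under $\Z^g$.

Let $M>0$ be an even integer such that the $Me'_j$ lie in $\Lambda$ and $Mb$ is integral, for all $\sigma$. Since $L$ is the square of a symmetric bundle, its Appell--Humbert semicharacter is trivial. For $q\neq0$, the classical factor of automorphy \cite[\S\S3.2 and 8.5]{BL} therefore gives a trivialization $\varepsilon_q$ of $\exp^*L$ on $\C^g$ which is rigidified, invariant under $\Z^g$, and satisfies $\varepsilon_q(nw)=\varepsilon_q(w)^{n^2}$ under \eqref{cube}. The function $\theta=\exp^*s/\varepsilon_q$ is $\Z^g$-periodic, and
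\begin{equation}\label{quasiperiod}
\theta(w;q)=\ee\left(\mu\cdot w+\tfrac12\mu\cdot\tau\mu\right)\theta(w+\tau\mu;q)\qquad(\mu\in M\Z^g).
\end{equation}

\begin{lem}\label{extension}
The $\varepsilon_q$ are the restrictions of a holomorphic trivialization $\varepsilon$ of $\exp^*L$ on $\C^g\times D$. In particular $\theta$ is holomorphic on $\C^g\times D$.
\end{lem}

\begin{proof}
The space $\C^g\times D$ is Stein and contractible, so $\exp^*L$ has a rigidified trivialization $\varepsilon'$. Write $\varepsilon'(2w)=e^{\phi(w,q)}\varepsilon'(w)^4$, with $\phi=\sum_{k\geq1}\phi_k$ and $\phi_k$ homogeneous of degree $k$ in $w$. For $q\neq0$ we have $\varepsilon'=e^{\rho}\varepsilon_q$ with $\rho(0)=0$, so that $\phi(w)=\rho(2w)-4\rho(w)$. Hence $\phi_2=0$, and
$$\varepsilon''=\varepsilon'\exp\Big(-\sum_{k\neq2}\frac{\phi_k}{2^k-4}\Big)$$
is a holomorphic trivialization which, for $q\neq0$, equals $e^{Q_q(w)}\varepsilon_q$ with $Q_q$ a quadratic form. The functions $\varepsilon''(w+e_i)/\varepsilon''(w)$ are holomorphic units on $\C^g\times D$, equal to $e^{Q_q(w+e_i)-Q_q(w)}$ for $q\neq0$. Taking their logarithmic derivatives in $w$, we see that the coefficients of $Q_q$ are holomorphic on $D$.
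\end{proof}

\section{Theta constants}\label{thetaconstants}

From now on we assume that $A$ has bad reduction at $P_K$, that is, $r\geq1$.

\subsection{The case of elliptic curves}
We first describe the model case; it is not used afterwards. Suppose that $g=1$ and that $1/j$ is regular along $P$. The Tate parameter $Q$ of $A$ is a power series in $1/j$ with integer coefficients, so that its leading term is a non-zero element of $\omega_P^{\otimes k}$ for some $k\geq1$. At each $\sigma$ we have $Q=\ee(\tau)$, a holomorphic function of $q_\sigma$ bounded by $1$ on the unit disc. By the Schwarz lemma the leading term has norm at most $1$. Hence $\adeg\omega_P\geq0$, and equality forces $Q$ to be a constant multiple of $q_\sigma^k$.

When $0<r<g$, the periods are trivializations of a Poincar\'e bundle rather than functions. We replace the powers of $Q$ by the series constructed below.

\subsection{Construction of the series $f_\chi$}
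Let $\widehat\OO_P$ be the completed local ring of $S_K$ at $P_K$. The bundle $L_0$ is trivial on $T$, so $L|_T$ has a rigidified trivialization $\varepsilon_T$ invariant under $[-1]$. The quotient $[n]^*\varepsilon_T/\varepsilon_T^{n^2}$ is a unit on $T$ with value $1$ at the origin, hence a character. Being invariant under $[-1]$, it is trivial.

Let $n\geq1$ and $\xi\in T[n](\overline K)$. This point lifts uniquely to an $n$-torsion section of $\GG$ over $\widehat\OO_P\otimes_KK(\zeta_n)$, still denoted by $\xi$. By \eqref{cube}, the module $\xi^*L^{\otimes n^2}$ has a canonical generator. This generator has a unique $n^2$-th root $\varepsilon_\xi\in\xi^*L$ which reduces to $\varepsilon_T(\xi)$. We put
$$\Theta_\xi=\frac{\xi^*s}{\varepsilon_\xi},\qquad f_{\chi,n}=\frac1{n^r}\sum_{\xi\in T[n]}\chi(\xi)^{-1}\Theta_\xi,$$
where $\chi\in\Z^r$ is a character of $T$. The construction is Galois equivariant, so that $f_{\chi,n}\in\widehat\OO_P$.

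On the analytic side, we expand
$$\theta(w;q)=\sum_{\chi\in\Z^r}\vartheta_\chi(w_2;q)\,\ee(\chi\cdot w_1).$$
The functions $\vartheta_\chi$ are holomorphic on $\C^{g-r}\times D$ and $\Z^{g-r}$-periodic. Comparing the coefficients of $\ee((\chi+\mu_1)\cdot w_1)$ in \eqref{quasiperiod} at $w_2=0$, we find, for $\mu\in M\Z^g$,
\begin{equation}\label{key}
\vartheta_{\chi+\mu_1}(0;q)=q^{k}\,\ee\left(\tfrac12\mu\cdot\tau_0\mu+\chi\cdot(\tau_0\mu)_1\right)\vartheta_\chi\big((\tau_0\mu)_2;q\big),
\end{equation}
where $k=\frac12\mu_1\cdot b\mu_1+\chi\cdot b\mu_1$.

\begin{prop}\label{series}
As $n\to\infty$, the series $f_{\chi,n}$ converges to an element $f_\chi$ of $\widehat\OO_P$. For every $\sigma$, the image of $f_\chi$ in $\C[[q_\sigma]]$ is $\vartheta_\chi(0;q_\sigma)$. Moreover, there is a $\chi$ such that $f_\chi(P)\neq0$.
\end{prop}

\begin{proof}
At $q=0$, the quotient $u=\varepsilon/\exp^*\varepsilon_T$ is a holomorphic unit on $\C^r\times\{0\}$ with $u(0)=1$ and $u(2w)=u(w)^4$. It is thus the exponential of a quadratic form. Being $\Z^r$-periodic, it equals $1$.

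Extend $\sigma$ to $\overline K$. The section $\xi$ becomes $q\mapsto\exp(w_1,0;q)$ for some $w_1\in\frac1n\Z^r$, and $\varepsilon(w_1,0;q)$ has the two properties which characterize $\varepsilon_\xi$. So $\Theta_\xi$ becomes $\theta(w_1,0;q)$, and $f_{\chi,n}$ becomes
$$\sum_{\chi'\equiv\chi\bmod n}\vartheta_{\chi'}(0;q).$$
As $b$ is positive definite on $\R^r$, formula \eqref{key} shows that the order of $\vartheta_{\chi'}(0;q)$ at $q=0$ tends to infinity with $\chi'$. This proves the first two assertions. Finally $\sum_\chi f_\chi(P)=\Theta_0(P)$ is non-zero by the choice of $s$.
\end{proof}

\subsection{Integrality}
A non-zero element of $\widehat\OO_P$ of order $k$ has a leading term in $\omega_P^{\otimes k}\otimes K$.

\begin{prop}\label{integrality}
There is an integer $\delta\geq1$ such that, for every $\chi$ with $f_\chi\neq0$, the leading term of $\delta f_\chi$ lies in $\omega_P^{\otimes k}$, where $k$ is the order of $f_\chi$.
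\end{prop}

\begin{proof}
Fix a finite place $v$ and use the notation of \S\ref{finiteplace}. Let $h\in R$ be the image of a local equation of the divisor $Z$ at $P(v)$. Then $h(0)\neq0$, and $h$ is a unit for all but finitely many $v$. It is therefore enough to show that $hf_\chi\in R$ for all $\chi$.

Let $B$ be the complement of the closed point in $\Spec R$. It is a regular scheme of dimension $1$ which maps to $S^\circ$. Line bundles on $B$ are trivial, and its ring of functions is $R$. Let $\ell\neq p$. By Lemma \ref{tame}, the points $\xi$ of $\ell$-power order form a subgroup of $A(\Frac R)$. This subgroup is divisible, so it has trivial image in the finite component group of the N\'eron model at each closed point of $B$. By Theorem \ref{SGA} (ii), each such $\xi$ is a section of $\GG$ over $B$.

Let $\xi$ be killed by $n=\ell^j$, and let $\varepsilon_1$ be a generator of $\xi^*L$ over $B$. As \eqref{cube} holds on $\GG$, the canonical generator of $\xi^*L^{\otimes n^2}$ is $u\varepsilon_1^{n^2}$ with $u\in R^\times$. Thus $\varepsilon_\xi=c\varepsilon_1$ with $c^{n^2}=u$. The ring $R$ is strictly henselian and $n$ is invertible in it, so it contains all the $n^2$-th roots of $u$. Hence $c\in R^\times$, and $\varepsilon_\xi$ generates $\xi^*L$ over $B$. Since $hs$ has no pole over $B$, we get $h\Theta_\xi\in R$.

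It follows that $hf_{\chi,\ell^j}\in R$ for all $j$. We conclude by letting $j$ tend to infinity, $R$ being $t$-adically closed in $\OO[1/p][[t]]$.
\end{proof}

\subsection{The inequality}

\begin{thm}\label{inequality}
We have $\adeg\omega_P\geq0$. If equality holds, then for every $\sigma$ the projection $y\mapsto y_1$ maps the kernel of $Y_\sigma(0)$ onto $\R^r$.
\end{thm}

\begin{proof}
Fix $\chi$ with $f_\chi(P)\neq0$, and a non-zero vector $\eta\in M\Z^r$. Let $\tau'_\sigma$ be the lower right block of size $g-r$ of $\tau_{0,\sigma}(0)$. By Lemma \ref{julia}, the group
$$\prod_\sigma\C^{g-r}/(\Z^{g-r}+M\tau'_\sigma\Z^{g-r})$$
is compact. The positive multiples of its element with components $(\tau_{0,\sigma}(0)(\eta,0))_2$ therefore return arbitrarily close to $0$. In other words, there is an infinite set of integers $m\geq1$, and for each of them and each $\sigma$ a vector $\mu=\mu_{\sigma,m}\in M\Z^g$, such that
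$$\mu_1=m\eta\qquad\text{and}\qquad(\tau_{0,\sigma}(0)\mu)_2\longrightarrow0\ \text{ in }\C^{g-r}/\Z^{g-r}.$$
Taking imaginary parts, we see that $\mu_{\sigma,m}/m$ converges to the unique vector $y_\sigma\in\R^g$ with $(y_\sigma)_1=\eta$ and $(Y_\sigma(0)y_\sigma)_2=0$.

We apply \eqref{key} to these vectors. The value at $q=0$ of the last factor tends to $\vartheta_\chi(0;0)=\sigma(f_\chi(P))$, which is not zero. For $m$ large, $f_{\chi+m\eta}$ is thus non-zero, of order
$$k_m=\tfrac12m^2\,\eta\cdot b\eta+m\,\chi\cdot b\eta,$$
and its leading term $\alpha_m$ satisfies
$$\log\|\alpha_m\|_\sigma=-\pi\,\mu_{\sigma,m}\cdot Y_\sigma(0)\mu_{\sigma,m}+O(m).$$
In particular the positive number $\eta\cdot b\eta$ does not depend on $\sigma$. By Proposition \ref{integrality}, $\delta\alpha_m$ is a non-zero element of $\omega_P^{\otimes k_m}$, so that
$$k_m\adeg\omega_P\geq-\sum_\sigma\log\|\delta\alpha_m\|_\sigma.$$
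Dividing by $m^2$ and passing to the limit, we obtain
$$\tfrac12(\eta\cdot b\eta)\,\adeg\omega_P\ \geq\ \pi\sum_\sigma y_\sigma\cdot Y_\sigma(0)y_\sigma.$$
By Lemma \ref{julia} every term on the right is non-negative, which proves the inequality. If $\adeg\omega_P=0$, all these terms vanish, and $y_\sigma$ lies in the kernel of $Y_\sigma(0)$. As $\eta$ is arbitrary, this gives the second assertion.
\end{proof}

\subsection{The case of equality}
We fix $\sigma$ again and write $\Gamma=\Gamma_\sigma$. Let $\R^2_z$ be the plane $\R^2$ with the complex structure given by $(x,y)\mapsto x+yz$. The group $\SL_2(\R)$ acts linearly on $\R^2$ in such a way that each element $\beta$ induces a $\C$-linear map $\R^2_z\to\R^2_{\beta z}$; the curve $\EE$ is the family $\R^2_z/\Z^2$.

Let $\cH$ be the space of $\R$-linear maps $\R^2\to V$ which are $\C$-linear from $\R^2_z$ to $V_z$ for every $z$, and let $V_1\subset V$ be the sum of their images. The space $V_1$ is stable under $\Gamma$. It depends neither on the identification of the universal cover with $\HH$ nor on the cusp.

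\begin{prop}\label{splitting}
If $\adeg\omega_P=0$, then the evaluation map $\R^2\otimes\cH\to V_1$ is an isomorphism, and it sends $(1,0)\otimes\cH$ onto $W\otimes\R$.
\end{prop}

\begin{proof}
Let $y$ be in the kernel of $Y(0)$. By Lemma \ref{julia}, the holomorphic function $\tau_0(q)y$ takes real values, so it is a constant $c\in\R^g$. The vectors
$$a=\sum_j(by)_je_j\qquad\text{and}\qquad a'=\sum_jy_je'_j-\sum_jc_je_j$$
of $V$, where the index $j$ runs over the $g$ coordinates, are represented in $V_z=\C^g$ by $by$ and $z\,by$. Hence $(1,0)\mapsto a$, $(0,1)\mapsto a'$ is an element of $\cH$. By Theorem \ref{inequality}, every $a\in W\otimes\R$ is obtained in this way.

The span $V'$ of these vectors $a$ and $a'$ has real dimension $2r$, and equals $\C^r\times\{0\}$ for every $z$. Its orthogonal $V''$ for $\psi$ is therefore a complex complement of it in each $V_z$. Moreover $V''$ is contained in $W^\perp\otimes\R$, so it is fixed by $\gamma$.

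Now let $\phi\in\cH$, so that $\phi(0,1)=z\phi(1,0)$ in $V_z$. The components of these two vectors in $V''$ satisfy the same relation and have coordinates invariant under $z\mapsto z+1$, so they are zero. The vectors of $V'$ have coordinates $x+zx'$ with $x,x'\in\R^r$ constant, and the relation forces $x'=0$ for $\phi(1,0)$. Thus $V_1=V'$, and $\phi\mapsto\phi(1,0)$ is an isomorphism of $\cH$ onto $W\otimes\R$. We conclude by counting dimensions.
\end{proof}

\begin{thm}\label{equality}
Suppose that $\adeg\omega_P=0$. Identify the universal cover of $U_\sigma$ with $\HH$ in any way such that three of the boundary points above $P$ lie in $\PP^1(\Q)$. Then $\Gamma$ is commensurable with $\PSL_2(\Z)$, and $V_1$ is the real homology of an abelian subscheme $A_1$ of $A_\sigma$ which becomes isogenous to $\EE^r$ over a finite \'etale cover. The quotient $A_\sigma/A_1$ has good reduction at $P$.
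\end{thm}

\begin{proof}
Each point of $\PP^1(\R)$ determines a line of $\R^2$, namely the one fixed by the unipotent elements of its stabilizer. Our three points give three distinct rational lines, which we may generate by vectors $v_1$, $v_2$ and $v_3=v_1+v_2$ of $\Q^2$. By Proposition \ref{splitting}, the subspaces $v_i\otimes\cH$ of $V$ are translates of $W\otimes\R$ under $\Gamma$, so they are defined over $\Q$. The first two span $V_1$, which is thus defined over $\Q$. The third is the graph of $v_1\otimes\phi\mapsto v_2\otimes\phi$, so this map is rational. Therefore
$$V_1\cap(\Lambda\otimes\Q)=\Q^2\otimes\cH_\Q$$
for some $\Q$-form $\cH_\Q$ of $\cH$.

The group $\Gamma$ acts on the subalgebra $M_2(\R)\otimes1$ of $\End V_1$ by conjugation through $\PSL_2(\R)$. It preserves the intersection of this subalgebra with $\End(V_1\cap\Lambda)$, which is an order of $M_2(\Q)$. The normalizer of such an order is commensurable with $\PSL_2(\Z)$, and $\Gamma$, being of finite covolume, has finite index in it.

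Let $\Gamma'\subset\SL_2(\Z)$ be a torsion-free subgroup of finite index mapping into $\Gamma$. It acts on the lattice $\cH\cap\Hom(\Z^2,\Lambda)$ of $\cH$, and preserves the quadratic form $\phi\mapsto\psi(\phi(0,1),\phi(1,0))$. This form is definite because $\psi$ is a polarization. Shrinking $\Gamma'$, we may thus assume that the action is trivial.

Abelian schemes over a smooth complex curve are equivalent to polarizable integral variations of Hodge structure of type $\{(-1,0),(0,-1)\}$ \cite[4.4.3]{Del}. So $V_1$ defines an abelian subscheme $A_1$, and a basis of the above lattice gives an isogeny $\EE^r\to A_1$ over $\Gamma'\backslash\HH$. Finally $(\gamma-1)V\subset V_1$, so that $A_\sigma/A_1$ has trivial monodromy at $P$.
\end{proof}

Together with Poincar\'e reducibility, this completes the proof of Theorem \ref{intro1}.

\section{Applications}

Let $\mathcal X(N)$ be the normalization in $X(N)$ of the projective $j$-line over $\Z[\zeta_N]$. Recall from \cite[Theorem 10.9.1]{KaM} that the cusps are disjoint sections of $\mathcal X(N)$, and that the completion along each of them is $\Z[\zeta_N][[q^{1/N}]]$, where $q$ is the Tate parameter. The integral model of $Y(N)$ is the complement of the cusps. The following statement contains Theorem \ref{intro2}.

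\begin{thm}\label{modular}
Let $A$ be an abelian scheme over $Y(N)_\C$ which satisfies one of the following conditions:
\begin{enumerate}[(a)]
\item $A$ is defined over a number field $K\ni\zeta_N$, and has semi-stable reduction at the generic points of those components of the closed fibres of $\mathcal X(N)_{\OK}$ which meet the cusps;
\item $A[12]$ is constant.
\end{enumerate}
Then $A$ is isogenous to $A_1\times A_2$, where $A_2$ extends to an abelian scheme over $X(N)_\C$ and $A_1$ becomes isogenous to a power of $\EE$ over a finite \'etale cover.
\end{thm}

\begin{proof}
Assume (a), and let $P$ be a cusp. We obtain a model $S$ as in \S\ref{notations}, with $U=Y(N)_K$, by removing from the smooth locus of $\mathcal X(N)_{\OK}$ the other cusps and the components of fibres which do not meet $P$. The module $\omega_P$ is generated by $d(q^{1/N})$, which has norm $1$ at every $\sigma$. So $\adeg\omega_P=0$.

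If $A$ has good reduction at all the cusps, we take $A_1=0$. Otherwise Theorem \ref{equality} applies at each cusp of bad reduction, with the usual coordinate on $\HH$. The subscheme $A_1$ which it provides is the same for all these cusps, since $V_1$ is. A complement $A_2$ of $A_1$ up to isogeny then has good reduction at every cusp.

Assume (b). We spread out $A$, with a basis of its $12$-torsion, over the product of $Y(N)$ and a smooth connected $\overline\Q$-variety. Specializing at a $\overline\Q$-point gives an abelian scheme $A'$ with the same monodromy representation, defined together with its $12$-torsion over a number field. It satisfies (a) by Theorem \ref{SGA} (iii), applied with $n=3$ or $n=4$. Hence the local system $H_1(A,\Q)$ is a direct sum $\mathbb V_1\oplus\mathbb V_2$, where $\mathbb V_2$ has trivial monodromy at the cusps and $\mathbb V_1$ is isomorphic to a power of $H_1(\EE,\Q)$ over a finite \'etale cover.

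It remains to see that this is compatible with the Hodge structure of $A$. We use the theorem of the fixed part \cite[4.1.2]{Del}, by which the global sections of our local systems of homomorphisms carry Hodge structures compatible with those of the fibres. The two summands have no common simple subquotient, so the projector onto $\mathbb V_1$ is a central idempotent in the endomorphism algebra of $H_1(A,\Q)$. The connected group which defines the Hodge structure acts by algebra automorphisms, so it fixes this idempotent. Thus $\mathbb V_1$ and $\mathbb V_2$ come from abelian subschemes $A_1$ and $A_2$. Over the cover, $\mathbb V_1$ is the tensor product of $H_1(\EE,\Q)$ with a constant Hodge structure of weight $0$. The latter is of type $(0,0)$, since $\mathbb V_1$ is of type $\{(-1,0),(0,-1)\}$. So $A_1$ is isogenous there to a power of $\EE$.
\end{proof}

\begin{rmk}\label{counterexample}
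\begin{enumerate}[(i)]
\item Here and below, $12$ may be replaced by any product of two coprime integers which are both at least $3$.
\item Some hypothesis is needed. If $\lambda$ is the Legendre function, then $\sqrt\lambda$ is a function on $Y(4)$, and $y^2=x(x-1)(x-\sqrt\lambda)$ is an elliptic curve over $Y(4)$. It has good reduction at the cusps where $\sqrt\lambda=-1$, while its $j$-invariant has a pole at those where $\sqrt\lambda=0$. So the conclusion of the theorem fails for it. It still fails over the finite \'etale cover which trivializes the $12$-torsion. In (b), one therefore cannot replace $\Gamma(N)$ by an arbitrary subgroup of finite index of $\SL_2(\Z)$.
\end{enumerate}
\end{rmk}

We now turn to ball quotients. Let $\mathsf k$ be an imaginary quadratic field, and $(\mathsf M,h)$ an isotropic hermitian $\OO_{\mathsf k}$-lattice of signature $(d,1)$, with $d\geq1$. The negative lines of the complex vector space $\mathsf M\otimes_\Z\R$ form a ball $\BB^d$. Its invariant K\"ahler metric has constant holomorphic sectional curvature, and we normalize it so that
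$$\cosh^2\left(\tfrac12\operatorname{dist}([x],[y])\right)=\frac{|h(x,y)|^2}{h(x,x)h(y,y)}.$$
We call \emph{Picard modular variety} a quotient $X=\Gamma\backslash\BB^d$, where $\Gamma$ is a torsion-free congruence subgroup of $\operatorname U(\mathsf M)$. We say that its level is divisible by $12$ if $\Gamma$ acts trivially on $\mathsf M/12\mathsf M$.

The variety $X$ carries a family of abelian varieties with homology $\mathsf M$ and with multiplication by $\OO_{\mathsf k}$. The complex structure at a negative line $l$ is $-i$ on $l$ and $i$ on $l^\perp$, and a multiple $\psi$ of $\im h$ is a polarization.

\begin{thm}\label{ball}
Let $X=\Gamma\backslash\BB^d$ and $X'=\Gamma'\backslash\BB^{d'}$ be Picard modular varieties, attached to lattices $(\mathsf M,h)$ and $(\mathsf M',h')$ over possibly different fields. Suppose that the level of $X'$ is divisible by $12$. If $f:X\to X'$ is a holomorphic map whose image is not relatively compact, then its lift $F:\BB^d\to\BB^{d'}$ is a totally geodesic isometric embedding.
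\end{thm}

\begin{proof}
We may replace $\Gamma$ by a neat congruence subgroup. For an isotropic line $c$ of $\mathsf M\otimes\Q$, the unitary transvections along $c$ which lie in $\Gamma$ form an infinite cyclic group $Z_c$. The toroidal compactification of $X$ \cite{AMRT} is smooth, its boundary is a smooth divisor, and the loops around the boundary components are generators of the groups $Z_c$.

Suppose that $f_*:\Gamma\to\Gamma'$ kills all the $Z_c$. Then near each boundary point $f$ lifts to a map with values in $\BB^{d'}$. This map extends across the boundary by Riemann's theorem, and keeps its values in $\BB^{d'}$ by the maximum principle. The image of $f$ is then relatively compact, a contradiction. So we can fix $c$ such that $f_*$ is non-trivial on $Z_c$, hence injective on it.

Let $\Pi\subset\mathsf M\otimes\Q$ be a plane which contains $c$ and is not orthogonal to it. Its negative lines form a totally geodesic disc $D_\Pi\subset\BB^d$, stable under $Z_c$. We first show that $F$ is an isometry on $D_\Pi$.

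The group $\SU(\Pi)$ is isomorphic to $\SL_2$ over $\Q$, compatibly with an isomorphism $D_\Pi\simeq\HH$. As $\Gamma$ is a congruence subgroup, it contains some $\Gamma(N)\subset\SU(\Pi)$ with $N\geq3$. We get a holomorphic map $Y(N)_\C\to X'$. The pull-back $A$ of the family over $X'$ has constant $12$-torsion, and it is algebraic by Borel's theorem \cite[Theorem 3.10]{Bor}. So Theorem \ref{modular} applies to it.

Put $V=\mathsf M'\otimes\R$ and $V_1=H_1(A_1,\R)=\R^2\otimes\cH$, where $\cH=\Hom(\EE,A_1)\otimes\R$ is computed over a finite cover. The space $V_1$ is spanned by the vanishing cycles at all the points of $\PP^1(\Q)$. It is therefore stable under the endomorphisms of $A$, which act on it through $\cH$; in particular it is stable under multiplication by $i$.

The stabilizer of $c$ in $\Gamma(N)$ is generated by a non-trivial element $\gamma$ of $Z_c$. Put $\gamma'=f_*\gamma$. Then $\gamma'\neq1$, and $(\gamma'-1)^2=0$ by Theorem \ref{SGA}. The image of $\gamma'-1$ is thus a non-zero totally isotropic complex subspace of $V$, hence a complex line, and $\gamma'$ is a transvection. The toric rank of $A$ at this cusp is therefore $2$. So $V_1$ is a complex plane containing an isotropic line.

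For $z\in D_\Pi$, the plane $V_1$ is stable under $i$ and under the complex structure at $F(z)$, hence under the reflection in the line $F(z)$. It is not contained in the positive definite space $F(z)^\perp$, so it contains $F(z)$. Thus $F$ maps $D_\Pi$ to the disc of negative lines of $V_1$.

The group $\SL_2(\R)$ acts on $V_1=\R^2\otimes\cH$, commuting with $i$. It preserves $\psi$, because it is generated by the rotation groups of the planes $\R^2_z$ and $\psi$ is of type $(1,1)$ at each $z$. It is therefore identified with $\SU(V_1)$. As each element $\beta$ carries the complex structure at $z$ to that at $\beta z$, the map $F|_{D_\Pi}$ is equivariant. It is then a biholomorphism onto the disc of $V_1$, and so an isometry.

Now keep the transvections $\gamma$ and $\gamma'$ obtained from one plane, and let $\Pi$ vary. Every $D_\Pi$ is stable under $\gamma$, so that
$$\operatorname{dist}(F(z),\gamma'F(z))=\operatorname{dist}(z,\gamma z)$$
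for $z\in D_\Pi$. The union of these discs is dense, so this holds on all of $\BB^d$. If $c_0$ generates $c$, we have $\gamma x=x+i\kappa h(x,c_0)c_0$ for some real $\kappa\neq0$, whence
$$\sinh\left(\tfrac12\operatorname{dist}([x],\gamma[x])\right)=\frac{|\kappa|\,|h(x,c_0)|^2}{-h(x,x)}.$$
The logarithm of this function differs locally from $-\log(-h(x,x))$ by a pluriharmonic function. It is thus a potential of the K\"ahler form of $\BB^d$, up to a universal constant factor. The same holds for $\gamma'$ on $\BB^{d'}$. Hence $F$ is a holomorphic isometric immersion. The two balls have the same constant holomorphic sectional curvature, so its second fundamental form vanishes by the Gauss equation.
\end{proof}

We end with an example where the degree is negative. It gives the exact amount by which two of three punctures must approach each other at the finite places for a non-isotrivial family to exist.

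\begin{cor}
Let $a\in\OK$ be non-zero, with $|N_{K/\Q}(a)|<16^{[K:\Q]}$. Then every abelian scheme over $\OK[t,1/(t(1-at))]$ is isotrivial over $K$. The constant $16$ is optimal.
\end{cor}

\begin{proof}
Take $S=\Spec\OK[t,1/(1-at)]$ and let $P$ be the section $t=0$. The curve $U_\sigma$ is uniformized by $t=\lambda/\sigma(a)$, where $\lambda=16q_\sigma+O(q_\sigma^2)$. Therefore
$$\adeg\omega_P=\log|N_{K/\Q}(a)|-[K:\Q]\log16<0.$$
By Theorem \ref{inequality}, the family has good reduction at $t=0$. It then extends over $\PP^1_\C$ minus two points. Its period map is a holomorphic map from $\C$ to a bounded domain, so it is constant.

For $a=16$, the elliptic curve $y^2+xy=x^3+4tx^2+tx$ has discriminant $t^2(1-16t)^2$ and non-constant $j$-invariant.
\end{proof}

When $a$ is a unit, Lemma \ref{tame} (i) applies at the three punctures, and the corollary can also be deduced from the classical Arakelov inequality. For other values of $a$, the sections $1/a$ and $\infty$ meet, and that argument is not available.

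\end{document}
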